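\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\w}{\mathbf{w}}
\newcommand{\en}[1]{\langle #1\rangle}

\title{Weighted Fourier restriction estimates that separate the sphere from the paraboloid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The weighted $L^2$ restriction estimate of Du and Zhang is sharp for the paraboloid in $\R^d$ when the weight has dimension $d-1\le\alpha<d$. We improve it by a power for the sphere, for every such $\alpha$ and every $d\ge15$. Consequently, in this range the spherical average Fourier decay rate of fractal measures is strictly larger than the parabolic one.
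\end{abstract}

\maketitle

\section{Introduction}

Let $\sigma$ be the surface measure on the unit sphere $S=S^{d-1}\subset\R^d$, and let
$$
Ef(x)=\int_S e^{ix\cdot\xi}f(\xi)\,d\sigma(\xi).
$$
Following \cite{DLWZ}, we call a weight $H:\R^d\to[0,1]$ \emph{$\alpha$-dimensional up to scale $s$} if $\int_{B(x,r)}H\le C_Hr^\alpha$ whenever $1\le r\le s$. For weights that are $\alpha$-dimensional up to scale $R$, Du and Zhang \cite{DZ} proved
\begin{equation}\label{eq:DZ}
\|Ef\|_{L^2(B(0,R),Hdx)}\lessapprox R^{\frac{\alpha}{2d}}\|f\|_2 .
\end{equation}

Their proof treats the sphere and the paraboloid alike. For the paraboloid, \eqref{eq:DZ} is sharp when $d-1\le\alpha\le d$, by the lattice examples of Bourgain \cite{Bo16} and Du \cite{Du}, and the case $\alpha=d-1$ gives the sharp $L^2$ Schr\"odinger maximal estimate. For the sphere no matching example has been found when $d\ge3$ and $\alpha<d$. We show that in high dimensions none exists.

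\begin{thm}\label{thm-main}
Let $d\ge15$ and $d-1\le\alpha<d$. There is $\eps_0=\eps_0(d,\alpha)>0$ such that, for all $R\ge1$, all $f\in L^2(S^{d-1})$ and all weights $H$ that are $\alpha$-dimensional up to scale $R$,
$$
\|Ef\|_{L^2(B(0,R),Hdx)}\lesssim R^{\frac{\alpha}{2d}-\eps_0}\|f\|_2 .
$$
The implicit constant depends only on $d$, $\alpha$ and $C_H$.
\end{thm}

The main application is to a problem of Mattila \cite{Ma}. Let $\beta_d(\alpha)$ be the supremum of the $\beta$ such that
$$
\int_S|\widehat\mu(R\xi)|^2\,d\sigma(\xi)\lesssim R^{-\beta}
$$
for all probability measures $\mu$ on the unit ball with $\mu(B(x,r))\lesssim r^\alpha$. Wolff \cite{Wo} completed the determination of $\beta_2$. In higher dimensions, after the work in \cite{Er,LR,DGOWWZ}, the best known bounds for $d\ge4$ and $d-1\le\alpha<d$ are
\begin{equation}\label{eq:known}
\frac{(d-1)\alpha}{d}=\alpha-1+\frac{d-\alpha}{d}\ \le\ \beta_d(\alpha)\ \le\ \alpha-1+\frac{d-\alpha}{d-1},
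\end{equation}
from \cite{DZ} and \cite{Du} respectively. The left side is the exact decay rate for averages over the paraboloid \cite{Du}. Mattila's motivation was Falconer's distance conjecture, a proof of which has now been announced \cite{OAI}. For recent work on the related rates for paraboloids and cones, see \cite{Ha,DHL}.

\begin{thm}\label{thm-decay}
If $d\ge15$ and $d-1\le\alpha<d$, then $\beta_d(\alpha)>\frac{(d-1)\alpha}{d}$.
\end{thm}

Indeed, dilate $\mu$ by $R$, multiply it by $R^\alpha$, and smooth it at unit scale. Theorem \ref{thm-main} gives $\int|Ef(Rx)|^2d\mu\lesssim R^{\alpha/d-\alpha-2\eps_0}\|f\|_2^2$, and Theorem \ref{thm-decay} follows by Cauchy--Schwarz and duality.

Du, Li, Wang and Zhang \cite{DLWZ} singled out the special case that contains the known extremal examples: weights on $\R^m$ that are $(m-1)$-dimensional up to scale $\sqrt R$. For the paraboloid they obtained the sharp exponent, which in $L^2$ is $\frac{m}{2(m+1)}$. For the sphere $S^{m-1}$ with $m\ge14$, the same weights satisfy
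$$
\|Ef\|_{L^2(B^m(0,R),Hdx)}\lesssim R^{\frac{m}{2(m+1)}-\eps_0}\|f\|_2 .
$$
To see this, use Theorem \ref{thm-main} in $\R^{m+1}$, in the form \eqref{eq:nbhd} below, with $\alpha=m$ and the weight $H(z)1_{[0,\sqrt R]}(t)$. Apply it to $\psi_1(z/R)\psi_2(t/\sqrt R)Ef(z)$, where the $\psi_i$ are band-limited cutoffs. This function has spectrum within $O(1/R)$ of $S^m$.

\begin{remark}
We do not determine $\beta_d(\alpha)$, our $\eps_0$ is not explicit, and the dimensions $3\le d\le14$ are not covered. We expect the upper bound in \eqref{eq:known} to be the true value when $d$ is large.
\end{remark}

Theorem \ref{thm-main} cannot be proved by the usual induction with parabolic rescaling, because small caps of the sphere rescale to the paraboloid, where it is false. Instead we study a hypothetical sharp example for \eqref{eq:DZ}, from small scales to large ones. We show that on small cubes its weight obeys a nearly lossless estimate, and that this property passes to larger and larger cubes. In the paraboloid example the property breaks down at the scale where the wave refocuses. On the sphere, such refocusing is impossible.

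Section \ref{sec-energy} collects facts about local energy, and Section \ref{sec-eg} sets up the hypothetical example. Section \ref{sec-base} treats the small scales by Bourgain's projection theorem. Section \ref{sec-broad} proves a broad estimate with mild dependence on transversality. Section \ref{sec-sum} proves the exponential sum estimate that excludes refocusing; this is the step that fails for the paraboloid. Section \ref{sec-mip} carries out the induction.

\subsection*{Notations}
Constants in $\lesssim$ and $\sim$ may depend on all fixed parameters, while a constant $C$ in an exponent depends only on $d$. The symbols $\lessapprox$ and $\approx$ allow factors $R^{o(1)}$. An \emph{$s$-cube} is a dyadic cube whose side is $s$ rounded to a power of two, and $N_s(Y)$ is the $s$-neighborhood of $Y$. A \emph{body} is a compact convex set symmetric about the origin. We omit errors that are $O(R^{-N})$ for every $N$.

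\section{Local Energy}\label{sec-energy}

We use \eqref{eq:DZ} in the following form. It is \cite[Corollary 1.7]{DZ}, which is stated for the paraboloid. As noted in that paper, the proof applies to positively curved hypersurfaces.

\begin{thm}\label{thm-DZ}
Let $Y\subset B(0,R)$ be a union of unit cubes with $|Y\cap B(x,r)|\le\gamma r^\alpha$ for all $x$ and all $r\ge1$. Then $\int_Y|Ef|^2\lessapprox\gamma^{2/d}R^{\alpha/d}\|f\|_2^2$. The same bound holds uniformly for the parabolic rescalings of caps of $S$.
\end{thm}

Suppose that $0\le H\le\lambda$ and $\int_{B(x,r)}H\le r^\alpha$ for $r\ge1$. Smoothing $H$ at unit scale and decomposing it into dyadic level sets, we get
\begin{equation}\label{eq:DZweight}
\int_{B(0,R)}|Ef|^2H\lessapprox\lambda^{1-2/d}R^{\alpha/d}\|f\|_2^2 .
\end{equation}

For $Y\subset\R^d$ and $\tau\subset S$, let $A(s;Y,\tau)$ be the best constant in
$$
\int_{Y\cap Q}|Ef|^2\le A(s;Y,\tau)\|f\|_2^2\qquad(Q\text{ an $s$-cube},\ \operatorname{supp}f\subset\tau),
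$$
and put $\ka(s;Y,\tau)=A(s;Y,\tau)/s$. We drop $\tau$ when $\tau=S$. The trace inequality $\int_{B(x,s)}|Ef|^2\lesssim s\|f\|_2^2$ says that $\ka\lesssim1$. If $\widehat G$ is supported in $N_{C/s}(\tau)$ and $\tau^*=S\cap N_{C'/s}(\tau)$ with $C'$ large, then
\begin{equation}\label{eq:nbhd}
\int_Y|G|^2\lesssim\ka(s;Y,\tau^*)\|G\|_2^2 .
\end{equation}
This is standard: multiply $G$ by a band-limited cutoff $\psi_Q$ for each $s$-cube, and write the product as an average of functions $e^{ix\cdot\zeta}Ef_\zeta$ with $|\zeta|\lesssim1/s$. In particular, $\ka(s';Y)\lesssim\ka(s;Y)$ for $s'\ge s$.

For a body $B$ with gauge $\|\cdot\|_B$, and for $N\ge2d$, define the \emph{local energy}
$$
\en{G}_{x+B}=\frac1{|B|}\int|G(x+y)|^2(1+\|y\|_B)^{-N}dy .
$$
It changes by a bounded factor when $x$ moves by an element of $CB$. If $B'\subset B$, then
\begin{equation}\label{eq:avg}
\int_{x+CB}\en{G}_{y+B'}\,dy\lesssim|B|\en{G}_{x+B},
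\end{equation}
provided the exponent $N$ on the left exceeds the one on the right by $d$. We pass to smaller bodies only boundedly many times, and we increase $N$ each time without comment.

\begin{lem}\label{lem-transport}
Let $B\supset B(0,s)$. If $|\partial^\gamma m|\lesssim_\gamma s^{|\gamma|}$ for all $\gamma$, then $\en{m(D)G}_{x+B}\lesssim\en{G}_{x+B}$. If $f$ is supported in a cap with center $v$ and radius $O(1/K)$, where $1\ll K\le s$, then
$$
\en{Ef}_{x+tv+B}\sim\en{Ef}_{x+B}\qquad\text{for }|t|\lesssim Ks .
$$
\end{lem}

\begin{proof}
Commuting $m(D)$ with the coordinate functions shows that its norm from $L^2(Q)$ to $L^2(Q')$, for $s$-cubes $Q,Q'$, decays rapidly in $\operatorname{dist}(Q,Q')/s$. This gives the first claim. For the second, take $v=e_d$. Then $Ef(\cdot+tv)=e^{it}m(D)Ef$, where $m(\xi)=\phi(K\xi')\exp\big(it(\sqrt{1-|\xi'|^2}-1)\big)$ and $\phi$ is a bump function. The first claim applies to $m$ and to $\bar m$.
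\end{proof}

\begin{lem}\label{lem-tubes}
Let $\tau$ be a cap with center $v$ and radius $O(1/K)$. Let $K\le s_0\le\dots\le s_J$ with $s_{j+1}\le Ks_j$. Suppose that every segment of length $s_{j+1}$ parallel to $v$ meets $N_{s_j}(Y)$ in length at most $\lambda_js_{j+1}$. Then $\ka(s_J;Y,\tau)\lesssim_J\prod_{j<J}\lambda_j$.
\end{lem}

\begin{proof}
We may assume that $Y$ lies in one $s_J$-cube. Let $I_j=\int_{N_{s_j}(Y)}\en{Ef}_{B(x,s_j)}dx$. Then $\int_Y|Ef|^2\lesssim I_0$ and $I_J\lesssim s_J\|f\|_2^2$. Averaging Lemma \ref{lem-transport} over $0\le t\le s_{j+1}$ and using \eqref{eq:avg}, we obtain
\[
I_j\lesssim\lambda_j\int_{N_{2s_{j+1}}(Y)}\en{Ef}_{B(x,s_j)}dx\lesssim\lambda_jI_{j+1}.\qedhere
\]
\end{proof}

\section{A Hypothetical Sharp Example}\label{sec-eg}

We will use the following pigeonholing lemma twice.

\begin{lem}\label{lem-reg}
Let $Z_1,\dots,Z_n$ be random variables, each taking $R^{O(1)}$ values. There is an event $\mathcal E$ of probability $\gtrapprox1$ such that, conditioned on $\mathcal E$, each $Z_i$ is uniform on its support up to factors $R^{o(1)}$.
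\end{lem}

\begin{proof}
Choose an event of probability $p\gtrsim(\log R)^{-n}$ on which, for each $i$, the probability of the value taken by $Z_i$ is constant up to a factor $2$. Then repeatedly delete any fiber $\{Z_i=z\}$ whose remaining probability is less than $\frac p{2n}\mathbb P(Z_i=z)$. At most $p/2$ is deleted in total.
\end{proof}

Fix $d\ge15$ and $d-1\le\alpha<d$, and put $c=d-\alpha$. \emph{From now on we assume that Theorem \ref{thm-main} fails for every $\eps_0>0$.} Then there is a sequence $R\to\infty$, with functions $F=Ef$ and weights $H$, such that $\|f\|_2=1$, $C_H\le1$ and $\int_{B(0,R)}|F|^2H\gtrapprox R^{\alpha/d}$. Sets and functions below depend on the term of this sequence, while exponents do not. We pass to subsequences freely.

Smooth $H$ at unit scale and pick a dyadic level set that carries $\gtrapprox R^{\alpha/d}$ of the integral. By \eqref{eq:DZweight} its level is $\approx1$. Pigeonholing once more, we find $M>0$ and a union $X\subset B(0,2R)$ of unit cubes $q$ such that
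\begin{equation}\label{eq:X}
|X\cap B(x,r)|\lessapprox r^\alpha\ \ (r\ge1),\qquad\int_q|F|^2\sim M\ \ (q\subset X),\qquad M|X|\approx R^{\alpha/d}.
\end{equation}
Apply Lemma \ref{lem-reg} to the $R^{j/n}$-cubes containing a random $q\subset X$, and let $n\to\infty$ slowly. We may then also assume that there is a Lipschitz function $\varrho$ on $[0,1]$ with
\begin{equation}\label{eq:rho}
|X\cap Q|\approx R^{-\varrho(u)}|Q|\quad\text{for every $R^u$-cube $Q$ meeting $X$},\qquad cu\le\varrho(u)\le du .
\end{equation}

We record two consequences of Theorem \ref{thm-DZ}. The first will show that $X$ is sparse at any scale where $\ka$ is small. Its rescaling step is the one in \cite{DZ,DLWZ}.

\begin{lem}\label{lem-rescale}
Let $s=R^u$ with $0\le u\le1/2$, let $Y\subset N_{Cs}(X)$, and let $g$ be supported in $\tau$. With $\tau^*=S\cap N_{C'/s}(\tau)$,
$$
\int_Y|Eg|^2\lessapprox\ka(s^2;Y,\tau^*)^{1-\frac2d}\,\ka(s;Y,\tau^*)^{\frac2d}\,R^{\frac2d\varrho(u)}R^{\frac\alpha d}\|g\|_2^2 .
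$$
\end{lem}

\begin{proof}
Write $g=\sum g_\theta$ over caps $\theta$ of diameter $\sim1/s$. For each $\theta$, tile $\R^d$ by tubes $T$ of width $s$ and length $s^2$ in the direction of $\theta$. Take a partition of unity $\{\psi_T\}$ with $\widehat\psi_T$ supported in the dual box. Fix $\eps>0$; in this proof $\lessapprox$ also absorbs $R^{C\eps}$.

Let $\lambda_Ts$ be the number of $s$-cubes that meet both $X$ and the dilate $R^\eps T$. Tubes with $\lambda_T=0$ are negligible on $Y$. For dyadic $\lambda$, set
$$
G_\lambda=\sum_\theta\sum_{\lambda_T\sim\lambda}\psi_TEg_\theta,\qquad W_\lambda=\sum_\theta\sum_{\lambda_T\sim\lambda}|T|\sup_{R^\eps T}|Eg_\theta|^2 .
$$
By orthogonality $\|G_\lambda\|_2^2\lessapprox W_\lambda$. By local orthogonality $\sum_Q\|\psi_QG_\lambda\|_2^2\lessapprox\lambda W_\lambda$, where the sum is over the $s$-cubes meeting $Y$. So \eqref{eq:nbhd}, at the scales $s^2$ and $s$, gives
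$$
\int_Y|G_\lambda|^2\lessapprox\min\{\ka(s^2),\lambda\ka(s)\}W_\lambda\le\ka(s^2)^{1-\frac2d}(\lambda\ka(s))^{\frac2d}W_\lambda .
$$

Now fix $\theta$ and rescale so that the tubes become unit cubes. The new scale is $R/s^2$. The preimage of a ball of radius $t$ is covered by $O(s)$ balls of radius $ts$, so it contains $\lessapprox s(ts)^\alpha$ of $X$. Each dilated tube with $\lambda_T\sim\lambda$ contains $\gtrapprox\lambda s^{d+1}R^{-\varrho(u)}$ of $X$. Hence Theorem \ref{thm-DZ} applies with $\gamma\lessapprox\lambda^{-1}s^{\alpha-d}R^{\varrho(u)}$ on each ball of radius $R/s^2$. These balls lie in a single layer of height $\lessapprox R/s^2$, so they receive almost orthogonal parts of $g_\theta$. By local constancy,
$$
W_\lambda\lessapprox s^2\gamma^{2/d}(R/s^2)^{\alpha/d}\|g\|_2^2\lessapprox\lambda^{-2/d}R^{\frac2d\varrho(u)}R^{\alpha/d}\|g\|_2^2 .
$$
It remains to sum over the $O(\log R)$ values of $\lambda$.
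\end{proof}

The second consequence will show that $X$ must fill the dual of any body in which $F$ has local spectrum. We call a multiplier $\psi$ \emph{$r$-local} if its kernel $k$ satisfies $\int|k(y)|(1+|y|/r)^Ndy\lesssim_N1$ for all $N$.

\begin{lem}\label{lem-dual}
Let $1\le r\le\sqrt R$ and $Y\subset X$. For each $r$-cube $Q$, let $\Om_Q$ be a body with $B(0,1/r)\subset\Om_Q\subset B(0,C)$, and let $m_Q$ be an $r$-local multiplier supported in $\Om_Q$. Suppose that $Y\cap Q$ has density $\lesssim\lambda$ in every translate of the polar body $\Om_Q^\circ$. Then
$$
\sum_Q\int_{Y\cap Q}|m_Q(D)F|^2\lessapprox\lambda^{1-2/d}M|X| .
$$
\end{lem}

\begin{proof}
Let $k_Q$ be the kernel of $m_Q$. The left side is $\lesssim\int|F|^2H$, where $H=\sum_Q1_{Y\cap Q}*|k_Q(-\cdot)|$. Multiplying $m_Q$ by a bump adapted to $\Om_Q$ does not change it, so each term of $H$ is $\lesssim\lambda$. Truncate the kernels to $|y|\le R^\eps r$. Then only $R^{C\eps}$ terms meet a given ball of radius $r$, and each term is an average of translates of $1_{Y\cap Q}$. Thus $H\lesssim R^{C\eps}\lambda$, and $\int_{B(x,t)}H\lessapprox R^{C\eps}t^\alpha$ for $1\le t\le r$. For $t\ge r$ the same bound follows from $\int_{B(x,t)}H\lesssim|X\cap B(x,2R^\eps t)|$. Now apply \eqref{eq:DZweight}.
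\end{proof}

\section{The Base Case}\label{sec-base}

\begin{prop}\label{prop-base}
For every $\eps>0$ there is $u\in(0,1/2]$ such that $A(R^u;X)\lessapprox R^{\eps u}$.
\end{prop}

We apply the Loomis--Whitney inequality in many short ranges of scales, as in \cite{Gu15}, and we do the accounting with entropy, in the spirit of \cite{HS}. Lemma \ref{lem-rescale} forces these inequalities to be nearly sharp. Unless the proposition holds, this contradicts Bourgain's projection theorem, which we quote from \cite[Theorem 3]{Bo10} and \cite[Theorem 1]{He}. Here $|\cdot|_\delta$ is the $\delta$-covering number.

\begin{thm}\label{thm-proj}
For every $\gamma>0$ there is $\eps>0$ such that the following holds for small $\delta$. Let $P\subset B^2(0,1)$ satisfy $\delta^{-\gamma}\le|P|_\delta\le\delta^{\gamma-2}$, and let $\mu$ be a probability measure on $S^1$. Suppose that
$$
|P\cap B(x,\rho)|_\delta\le\delta^{-\eps}\rho^\gamma|P|_\delta,\qquad\mu(B(e,\rho))\le\delta^{-\eps}\rho^\gamma
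$$
for all $x$, $e$ and $\rho\ge\delta$. Then there is $e\in\operatorname{supp}\mu$ such that $|e\cdot P'|_\delta\ge\delta^{-\eps}|P|_\delta^{1/2}$ for every $P'\subset P$ with $|P'|_\delta\ge\delta^\eps|P|_\delta$.
\end{thm}

\subsection{Flat directions}
Let $\pi_\nu$ be the orthogonal projection onto $\nu^\perp$. Call a union of unit cubes $X'\subset X$ \emph{$(j,\ell,\eps)$-flat} if $|X'|\ge\ell^{-\eps}|X|$ and each $\ell$-cube $Q$ carries orthonormal vectors $\nu_1(Q),\dots,\nu_j(Q)$ with
$$
\sum_Q|\pi_{\nu_i(Q)}(X'\cap Q)|\le\ell^{-1+\eps}|X|\qquad(1\le i\le j).
$$
The corresponding sum over $\ell'$-cubes, for $\ell'\le\ell$, is then $\lesssim\ell^\eps|X|/\ell'$.

Let $j\in\{0,\dots,d\}$ be the largest integer with this property: for every $\eps>0$ there is $v>0$ such that, along a subsequence, a $(j,\ell,\eps)$-flat set exists with $R^v\le\ell\le R^{1/2}$. Put $k=d-j$. By maximality there is $t\in(0,1]$ such that
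\begin{equation}\label{eq:max}
\text{for each $v>0$ and all large $R$, no $(j+1,\ell,t)$-flat set has $R^v\le\ell\le R^{1/2}$.}
\end{equation}

Fix $0<\eps_1\le c/(2d)$. We will prove Proposition \ref{prop-base} with $C\eps_1$ in place of $\eps$. Choose $\eps_2\gg\eps_3\gg\dots\gg\eps_7$, each a negative power of two that is small in terms of $d,c,t,\eps_1$ and the preceding ones.

If $j=0$, put $X'=X$ and $U=1$. If $j\ge1$, pass to a subsequence with a $(j,\ell,\eps_7)$-flat set $X'$ and $\ell\approx R^v$, $v>0$. In this case let $U$ be any of the numbers $2^{-p}v$, $0\le p\le d/\eps_4$. In both cases set
$$
\eta=\eps_4U,\qquad L=R^\eta,\qquad K=L^2,\qquad\delta_1=L^{-\eps_5},\qquad\delta_0=L^{-\eps_6}.
$$
When $j\ge1$, the choice of $\eps_7$ ensures that $\ell^{\eps_7}\le\delta_0^{-t/8}$. Each $K$-cube $Q$ inherits $j$ \emph{flat directions}, and we denote their span by $V_Q$.

\begin{lem}\label{lem-slab}
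Let $1/L\le\delta\lesssim\delta_0$. For each $K$-cube $Q$, let $\nu_Q\perp V_Q$ be a unit vector, and let $m_Q$ be a $K$-local multiplier supported in $\{|\xi|\le2,\ |\xi\cdot\nu_Q|\le\delta\}$. Then
$$
\|m_Q(D)F\|_{L^2(q)}\le\delta^{t/4}M^{1/2}\qquad(q\subset X'\cap Q),
$$
with at most $2\delta^{t/4}|X|$ exceptional cubes $q$ in total.
\end{lem}

\begin{proof}
Divide each $\delta^{-1}$-cube in $Q$ into columns of unit width parallel to $\nu_Q$, and assign the cubes of $X'$ to columns by their centers. The columns with at least $C\delta^{t-1}$ cubes contain fewer than $\delta^t|X|$ cubes in total. Otherwise those cubes would form a $(j+1,\delta^{-1},t)$-flat set, contrary to \eqref{eq:max}. To the other cubes apply Lemma \ref{lem-dual} with $\lambda=\delta^t$, and then Chebyshev's inequality. This suffices because $1-2/d>3/4$.
\end{proof}

\subsection{Significant caps}
Partition $S$ into caps $\tau$ of diameter $\sim1/K$, and let $F_\tau=E(f1_\tau)$. In the manner of \cite{BG}, call $\tau$, and also its center, \emph{significant} for a $K$-cube $Q$ if $\int_{3Q}|F_\tau|^2\ge K^{-2d}M$. Suppose that $m$ vanishes on the significant caps and that $|\partial^\gamma m|\lesssim L^{3|\gamma|/2}$. Then its kernel is negligible outside $B(0,K/2)$. Summing over the $O(K^{d-1})$ other caps, we get
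\begin{equation}\label{eq:insig}
\|m(D)F\|_{L^2(Q)}\lesssim K^{-1}M^{1/2}.
\end{equation}

\begin{lem}\label{lem-caps}
After discarding $K$-cubes that contain at most half of $X'$, each remaining $K$-cube $Q$ meeting $X'$ has the following properties.
\begin{enumerate}
\item There are significant centers $v_1,\dots,v_k$ such that $|\det(v_1,\dots,v_d)|\ge\delta_0^k$, where $v_{k+1},\dots,v_d$ are the flat directions.
\item Suppose $k\ge2$. Write $\xi=\sum\xi_lv_l$, and for $i\le k$ let $i'\in\{1,\dots,k\}$ be $i+1$ modulo $k$. For each $i\le k$ there is a probability measure $\mu_{Q,i}$ on the significant centers with $|\xi_i|,|\xi_{i'}|\ge\delta_1^2$, such that
$$
\mu_{Q,i}\{\xi_{i'}/\xi_i\in I\}\lesssim(|I|/\delta_1)^{t/8}\qquad\text{for all intervals with }|I|\ge1/L .
$$
\end{enumerate}
\end{lem}

\begin{proof}
Choose $v_1,\dots,v_k$ one at a time, each at distance at least $\delta_0$ from the span of $V_Q$ and its predecessors. If this is impossible, then all significant caps lie in a slab of width $O(\delta_0)$ containing $V_Q$. Take a bump function equal to $1$ on that part of the slab which lies in $B(0,3/2)$. Lemma \ref{lem-slab} and \eqref{eq:insig} give $\|F\|_{L^2(q)}=o(M^{1/2})$ for every nonexceptional $q\subset X'\cap Q$. By \eqref{eq:X}, all cubes of $X'\cap Q$ are therefore exceptional. So the $K$-cubes failing (1) contain $O(\delta_0^{t/4}|X|)=o(|X'|)$ cubes of $X'$.

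For (2), fix $i$. Let $\Theta$ be the set of significant centers at distance at least $\delta_0$ from the hyperplane $\xi_i=0$. Suppose that some nonempty $\Theta'\subset\Theta$ has at most $|I|^{t/8}\#\Theta'$ elements with $\xi_{i'}/\xi_i\in I$, for every dyadic interval with $1/L\le|I|\le\delta_1$. Then we remove the elements with $|\xi_{i'}/\xi_i|<\delta_1$ and take the uniform measure on the rest.

If there is no such $\Theta'$, we exhaust $\Theta$ by repeatedly removing the elements belonging to an offending interval. Each step multiplies the number of elements by at most $1-|I|^{t/8}$. We obtain distinct dyadic intervals $I_l$ that cover all the ratios and satisfy $\sum_l|I_l|^{t/8}\lesssim\log R$. Order them by decreasing length. Take bumps $\phi_l$ equal to $1$ on $2I_l$ and supported in $3I_l$, and put $\tilde\phi_l=\phi_l\prod_{l'<l}(1-\phi_{l'})$. The supports of the bumps of any one length have bounded overlap, so $|\tilde\phi_l^{(n)}|\lesssim|I_l|^{-n}$.

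Let $m_0$ be a bump equal to $1$ within $2\delta_0$ of $\{\xi_i=0\}$, and let $m_l=(1-m_0)\tilde\phi_l(\xi_{i'}/\xi_i)$. Cut all these functions off smoothly to $B(0,2)$. Then \eqref{eq:insig} applies to $1-m_0-\sum m_l$. Moreover, $\delta_0^Cm_l$ is $K$-local, and it is supported in a slab of width $\delta_0^{-C}|I_l|$ that contains $V_Q$.

Each $Q$ has $O(\delta^{-t/8}\log R)$ intervals of length $\delta$. Number them, and apply Lemma \ref{lem-slab} once for each length and each number. Since
$$
\sum_{\delta\le\delta_1\text{ dyadic}}\delta^{-t/8}\,\delta^{t/4}\,\delta_0^{-C}\log R\le\delta_0,
$$
we again find that $\|F\|_{L^2(q)}=o(M^{1/2})$ with only $o(|X'|)$ exceptions. So the $K$-cubes failing (2) also contain $o(|X'|)$ cubes of $X'$.
\end{proof}

\subsection{Entropy}
By pigeonholing, we can keep a family of $K$-cubes, containing at least $L^{-C}|X|$ of $X'$, on which $v_1,\dots,v_k$ are constant and the flat directions are within $1/K$ of fixed unit vectors. We rename these fixed vectors $v_{k+1},\dots,v_d$. This changes the ratios in Lemma \ref{lem-caps} by less than $1/L$.

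Let $x$ be the center of a uniformly random unit cube in this part of $X'$, and let $Q$ be its $K$-cube. Choose $w_i$ according to $\mu_{Q,i}$ and put $\w=(w_1,\dots,w_k)$. If $k\le1$, then $\w$ is empty. A \emph{basis} will mean $(v_1,\dots,v_d)$, or the result of replacing one of $v_i,v_{i'}$ by $w_i$ for a single $i$. The first $k$ vectors of any basis are significant for $Q$.

A \emph{window} is an interval $[a,b]\subset[0,U]$ of length at most $\eta$ with endpoints in the grid $\eps_3\eta\mathbb Z$. Let $Q_a$ be the $R^a$-cube containing $x$, and let $T_{w,a}$ be the $R^a$-cell of $w^\perp$ containing $\pi_wx$. Apply Lemma \ref{lem-reg} to the finitely many discrete variables used below and to all their tuples. Along a subsequence, each such variable $Z$ is then essentially uniform on $\approx R^{h(Z)}$ values. So $h$ is a limit of normalized Shannon entropies and obeys the Shannon inequalities. We write $I$ for the associated mutual information. Note that $h(\w)\le C\eta$.

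Passing to coordinates in a basis distorts lengths by at most $\delta_1^{-C}$, and so changes entropies by $O(\eps_5\eta)$. We do this a number of times that is bounded in terms of $\eps_3$ and $\eps_4$. The total error is much smaller than $\eps_3\eta$, and we suppress it.

For a basis vector $w$ and a window $[a,b]$, define
$$
\chi_w[a,b]=b-a-h(Q_a\mid T_{w,a},Q_b,\w)\in[0,b-a].
$$
Thus, given $\w$, the cubes $Q_a$ fill a fraction $\lessapprox R^{-\chi_w[a,b]}$ of any $R^a\times R^b$ tube parallel to $w$. The chain rule gives $\chi_w[a,b]\ge\chi_w[a,a']+\chi_w[a',b]$ for $a<a'<b$.

Fix a partition of $[0,U]$ into windows. Let $\chi_w(a)$ be the sum of $\chi_w$ over the windows in $[0,a]$, interpolated linearly between their endpoints. The next three facts hold for every partition.

\smallskip
\emph{Significant directions.} Let $w$ be one of the first $k$ vectors of a basis, and fix the value of $\w$. Let $\tau$ be the cap of $w$, and let $Y$ be the union of the cubes $3Q$ over the possible values of $Q$. There are at least $L^{-C}|X|$ such values, so $\int_Y|F_\tau|^2\ge L^{-C}R^{\alpha/d}$. Lemma \ref{lem-tubes} gives $\ka(R^a;Y,C\tau)\le L^CR^{-\chi_w(a)}$. Lemma \ref{lem-rescale} therefore implies
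\begin{equation}\label{eq:key}
(d-2)\chi_w(2a)+2\chi_w(a)\le2\varrho(a)+C\eta\qquad(0\le a\le U/2).
\end{equation}
(For $a\le2\eta$ this is trivial.) If $U=1$, the bound on $\ka(R;Y,C\tau)$ also gives
\begin{equation}\label{eq:key1}
\chi_w(1)\le c/d+C\eta .
\end{equation}

\emph{Flat directions.} Let $w=v_l$ with $l>k$. Let $W$ record the $\ell$-cube of $x$ and the unit cell of the projection of $x$ along the corresponding exact flat direction. It takes $\lesssim\ell^{-1+\eps_7}|X|$ values, so $h(x\mid W,\w)\ge v-C\eta$. Also $h(Q_U\mid W,\w)\le v-U$, and $(W,Q_b)$ determines $T_{w,a}$ up to $O(1)$ choices. The chain rule now yields
\begin{equation}\label{eq:flat}
\chi_w(U)\le C\eta .
\end{equation}

\emph{Loomis--Whitney.} Given a basis and a window, let $y_1,\dots,y_d$ be the coordinates of $x$ in that basis at resolution $R^a$. With all entropies conditioned on $(Q_b,\w)$, put
$$
\Gamma[a,b]=h(y_1,\dots,y_d)-\sum_lh(y_l\mid y_{\ne l}).
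$$
The chain rule, started at $y_l$, shows that $\Gamma[a,b]\ge I(y_l;y_{\ne l})\ge0$ for every $l$. The sum of $\chi_w[a,b]$ over the basis equals $d(b-a)-h(Q_a\mid Q_b,\w)+\Gamma[a,b]$. We add this over the windows, and use \eqref{eq:flat} and $h(x\mid Q_a,\w)\le da-\varrho(a)$. At each endpoint $a$ of the partition we obtain
\begin{equation}\label{eq:LW}
\sum_{w\text{ significant}}\chi_w(a)\ge\varrho(a)+\sum_{\text{windows in }[0,a]}\Gamma-C\eta,
\end{equation}
where the sum on the left is over the first $k$ vectors of the basis.

\subsection{Proof of Proposition \ref{prop-base}}
By \eqref{eq:key} and \eqref{eq:LW}, $k\le1$ would give $\varrho(U)\le C\eta$, contrary to \eqref{eq:rho}. So $k\ge2$. Write $\chi_i$ for the function $\chi_{v_i}$ associated with the finest partition.

Suppose first that $\chi_i(a)>(1-\eps_1)a$ for some $i\le k$ and some $a\in[\eta/\eps_1,U/2]$. Since $\chi_i$ is $1$-Lipschitz, $\chi_i(a')\ge a'-\eps_1a$ for all $a'\le a$. By \eqref{eq:key}, $\varrho(a')\ge(d-1)a'-C\eps_1a$ for $a'\le a/2$. This means that $|X\cap B(x,s)|\lessapprox R^{C\eps_1a}s$ for $1\le s\le R^{a/2}$. The kernel of $EE^*$ is $O((1+|x|)^{-(d-1)/2})$, so Schur's test gives $A(R^{a/2};X)\lessapprox R^{C\eps_1a}$, as required.

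It remains to derive a contradiction if, for every choice of $U$,
\begin{equation}\label{eq:contra}
\chi_i(a)\le(1-\eps_1)a\qquad\text{for all }i\le k\text{ and }\eta/\eps_1\le a\le U/2 .
\end{equation}

\emph{Step 1: there are many mixed windows.} Call a window $[b-\eta,b]$ \emph{mixed} if, for some $i\le k$,
\begin{equation}\label{eq:mixed}
\chi_i(b)-\chi_i(b-s)\le(1-\eps_2)s\quad(0\le s\le\eta),\qquad\chi_i(b)-\chi_i(b-\eta)\ge\eps_2\eta .
\end{equation}
Let $\eta/\eps_2\le a_1\le\eps_1U/8$, and put $a_0=\eps_1a_1/2$ and $a_2=4a_1/\eps_1$. We claim that there is a mixed window with $b\in[a_0,a_2]$.

By \eqref{eq:LW} and \eqref{eq:rho}, some $i$ has $\chi_i(a_1)\ge\eps_1a_1$. Let $\phi(a)=(1-\eps_2)a-\chi_i(a)$. Call a grid point $b$ a \emph{record} if it maximizes $\phi$ on $[b-\eta,b]$; this is the first condition in \eqref{eq:mixed}. A grid point maximizing $\phi$ on $[0,a_2]$ is a record, and by \eqref{eq:contra} it exceeds $a_1$.

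Suppose that the second condition in \eqref{eq:mixed} fails at every record $b\in[a_0,a_2]$. For such $b$, the function $\phi$ increases by at least $\eta/4-2\eps_2\eta$ on $[b-\eta/2,b-\eta/4]$. Since $\phi'\ge-\eps_2$, its maximum on $[b-2\eta,b-\eta/4]$ is attained at a grid point $b'\ge b-\eta/2$. This point is again a record, and $\chi_i(b)-\chi_i(b')\le4\eps_2(b-b')$. Descending in this way to $a_0$, we get $\chi_i(a_1)\le a_0+4\eps_2(a_1+\eta)<\eps_1a_1$. This contradiction proves the claim.

Letting $a_1$ run through a geometric progression, we obtain $J$ disjoint mixed windows in $[0,U/2]$, where $J\to\infty$ as $\eps_4\to0$. Since $h(\w)\le C\eta$, all but $C/\eps_3$ of them satisfy
\begin{equation}\label{eq:stable}
I(Q_{b-\eta};\w\mid Q_b)\le\eps_3\eta .
\end{equation}

\emph{Step 2: in a mixed window satisfying \eqref{eq:stable}, some basis has $\Gamma\ge\eps_3\eta$.} Suppose not, and let $i$ be as in \eqref{eq:mixed}. Write $x=\sum x_lv_l$, and let $\zeta$ be the ratio $\xi_{i'}/\xi_i$ at $\xi=w_i$. Let $y$, $y'$ and $z$ denote $x_i$, $x_{i'}$ and $x_{i'}-\zeta x_i$ at resolution $R^{b-\eta}$. Fix a value of $Q_b$. Let $P$ be the set of values of $(y,y')$, rescaled to lie in the unit ball, so that the resolution is essentially $\delta=1/L$.

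For $s\le\eta$ in the grid, the chain rule over the finest windows shows that, given $Q_b$, the entropy of $x_i$ at resolution $R^{b-s}$ is at least
$$
s-\big(\chi_i(b)-\chi_i(b-s)\big)\ge\eps_2s .
$$
By uniformity, $|P\cap B(\cdot,\rho)|_\delta\le L^{C\eps_3}\rho^{\eps_2}|P|_\delta$ for $\rho\ge\delta$. In particular $|P|_\delta\ge L^{\eps_2/2}$. In the other direction, the original basis gives
$$
h(y\mid Q_b,\w)\le\eta-\chi_{v_i}[b-\eta,b]+\Gamma[b-\eta,b]\le(1-\eps_2+\eps_3)\eta .
$$
Together with \eqref{eq:stable}, this shows that $|P|_\delta\le L^{2-\eps_2/2}$. By Lemma \ref{lem-caps}, the law of $\zeta$ given $Q_b$ assigns mass at most $L^{\eps_3}\rho^{t/8}$ to intervals of length $\rho\ge\delta$. So the hypotheses of Theorem \ref{thm-proj} hold with $\gamma=\eps_2/2$.

When $w_i$ replaces $v_i$, two of the coordinates of $x$ are multiples of $x_i$ and $x_{i'}-\zeta x_i$. When $w_i$ replaces $v_{i'}$, two of them are multiples of $x_{i'}$ and $x_{i'}-\zeta x_i$. Hence, conditioned on $(Q_b,\w)$, both $I(y;z)$ and $I(y';z)$ are at most $\eps_3\eta$. With the same conditioning,
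$$
2h(z)\le h(y'\mid y)+h(y\mid y')+2\eps_3\eta\le h(y,y')+2\eps_3\eta .
$$
For each value of $\w$, let $P'\subset P$ be the conditional support of $(y,y')$. By \eqref{eq:stable}, $|P'|_\delta\ge L^{-C\eps_3}|P|_\delta$. By the last display, the projection of $P'$ in the direction $(-\zeta,1)$ has covering number at most $L^{C\eps_3}|P|_\delta^{1/2}$. This contradicts Theorem \ref{thm-proj}, because $\eps_3$ is small in terms of $\eps_2$.

\emph{Step 3: conclusion.} Use the partition consisting of the $J$ mixed windows and the finest windows elsewhere. There are at most $2d+1$ bases. For one of them, the sum $\Sigma$ of $\Gamma$ over the windows in $[0,U/2]$ is at least $(J\eps_3-C)\eta/(2d+1)$. By the choice of $\eps_4$, this is as large a multiple of $\eta$ as we please.

If $k=d$, then \eqref{eq:key1} and \eqref{eq:LW} give $\varrho(1)+\Sigma\le c+C\eta$, contrary to \eqref{eq:rho}. If $k\le d-1$, we sum \eqref{eq:key} at $a=U/2$ over the first $k$ vectors of the basis and use \eqref{eq:LW}:
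$$
(d-2)\varrho(U)+d\Sigma\le2(k-1)\varrho(U/2)+C\eta\le2(d-2)\varrho(U/2)+C\eta .
$$
Hence $\varrho(U/2)/(U/2)\ge\varrho(U)/U+\eps_4$. This holds for $U=2^{-p}v$ with $0\le p\le d/\eps_4$, which is impossible because $0\le\varrho(u)/u\le d$. \qed

\section{A Broad Estimate}\label{sec-broad}

For nonnegative weights $a=(a_v)$ on a finite set of unit vectors, let
$$
V(a)=\Big(\sum_{v_1,\dots,v_d}a_{v_1}\cdots a_{v_d}\,|\det(v_1,\dots,v_d)|\Big)^{1/d}.
$$
We use the endpoint multilinear Kakeya inequality of Guth \cite{Gu10}, in the affine invariant form of \cite{BG} and \cite[Theorem 1]{CV}. If each $g_v\ge0$ is constant along lines parallel to $v$, then
\begin{equation}\label{eq:MK}
\|V((g_v(\cdot))_v)\|_{L^{d/(d-1)}(\R^d)}\lesssim\sum_v\int_{v^\perp}g_v .
\end{equation}
Iterating \eqref{eq:MK} on cubes would pay for poor transversality at every step. We iterate it on bodies adapted to the directions, so that the losses telescope. A related sharp estimate in $\R^3$ is due to Ramos \cite{Ra}.

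Fix $0<u\le1/2$ and $0<\eps<1$, and let $r=R^u$. Partition $S$ into caps $\tau$ of diameter $\sim1/r$, with centers $v_\tau$, and let $F_\tau=E(f1_\tau)$. Call a body $\Om\subset\overline{B(0,1)}$ \emph{thin} if one of the following holds:
\begin{enumerate}
\item[(a)] it lies in a slab $\{|\xi\cdot\nu|\le r^{\eps-1}\}$, $|\nu|=1$;
\item[(b)] it lies in no such slab, and $|\Om|\le r^{-2}$.
\end{enumerate}
A body that is not of type (a) contains $B(0,r^{\eps-1})$.

\begin{prop}\label{prop-broad}
Let $Y\subset B(0,CR)$ be a union of $r$-cubes $Q$, with centers $x_Q$. One can assign $O_{u,\eps}(1)$ thin bodies to each $Q$ so that, if $\mathcal B(Q)$ is the set of caps whose centers lie in none of them, then
$$
\sum_{Q\subset Y}|Q|\sum_{\tau\in\mathcal B(Q)}\en{F_\tau}_{B(x_Q,r)}\lesssim r^{4/d+\eps}|Y|^{1/d}\|f\|_2^2 .
$$
\end{prop}

\begin{proof}
For a set $\Theta$ of caps, let $\Om(\Theta)$ be the convex hull of the points $\pm v_\tau$, $\tau\in\Theta$. Fix a small $\eta>0$ and a large $N$. We claim that, for any weights $a$, the set $\Theta$ splits into $O(1)$ classes. One class has weight at most $R^{-N}a(\Theta)$. Each other class $\Theta'$ either has $\Om(\Theta')$ thin or satisfies
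\begin{equation}\label{eq:class}
|\Om(\Theta')|^{1/d}a(\Theta')\lesssim R^{2\eta}V(a).
\end{equation}

To prove the claim, suppose that $\Om(\Theta)$ is not thin. By John's theorem, a linear map makes it comparable to the unit ball. If every slab $\{|\xi\cdot\nu|\le R^{-\eta}\}$ then misses a fraction $R^{-\eta}$ of the weight, choosing $d$ vectors successively gives \eqref{eq:class}. Otherwise, set aside the caps outside an offending slab. This reduces the volume of the convex hull by a factor $\gtrsim R^\eta$. After $O(1/\eta)$ such steps we reach a class of the required kind, and it carries all but $O(R^{-\eta})$ of the weight. Repeating the procedure $O(N/\eta)$ times on the caps set aside proves the claim.

A \emph{state} consists of a body $\Om$ that is not thin, a set $\Theta$ of caps with centers in $\Om$, a translate $B$ of $\ell\Om$ with $\ell\ge r^{2-\eps}$, and a union $Y_B$ of cubes of $Y$ with centers in $B$. Its \emph{flux} is
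$$
\Phi=\frac{|B|}{\ell}\sum_{\tau\in\Theta}\en{F_\tau}_B .
$$
We show by induction on $n\ge1$ that, if $\ell\le r^{2+(n-1)\eps}$, then $O(1)$ thin bodies can be assigned to each cube of $Y_B$ so that
\begin{equation}\label{eq:state}
\sum_{Q\subset Y_B}|Q|\sum_{\tau\in\Theta\cap\mathcal B(Q)}\en{F_\tau}_{B(x_Q,r)}\lesssim R^{2n\eta}r^{4/d}|\Om|^{1/d}|Y_B|^{1/d}\Phi .
\end{equation}
The classes of tiny weight contribute $O(R^{C-N}\|f\|_2^2)$ altogether, and we ignore them.

Let $B_0=B(0,r)$ if $\ell\le r^2$, and let $B_0=\ell'\Om$ with $\ell'=r^{-\eps}\ell$ otherwise. In both cases $B(0,\max\{r,\ell/r\})\subset B_0\subset\ell\Om$. Put $a_\tau(x)=\en{F_\tau}_{x+B_0}$. By Lemma \ref{lem-transport},
$$
a_\tau(x)\lesssim g_\tau(x):=\frac1\ell\int_\R(1_{4B}a_\tau)(x+tv_\tau)\,dt\qquad(x\in3B,\ \tau\in\Theta).
$$
So \eqref{eq:MK} and \eqref{eq:avg} give
\begin{equation}\label{eq:flux}
\|V(a(\cdot))\|_{L^{d/(d-1)}(3B)}\lesssim\Phi .
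\end{equation}

Suppose $\ell\le r^2$. For each $Q$, apply the claim to the weights $a(x_Q)$ and assign the thin hulls to $Q$. The other classes have $|\Om(\Theta')|\ge r^{-2}$, so their weight is $\lesssim R^{2\eta}r^{2/d}V(a(x_Q))$. H\"older's inequality, \eqref{eq:flux} and $|\Om|\ge r^{-2}$ now give \eqref{eq:state}.

Suppose $\ell>r^2$. Cover $B$ by boundedly overlapping translates $B'=x'+B_0$ with $x'\in B$, and distribute the cubes of $Y_B$ among them. In each $B'$, apply the claim to $a(x')$ and assign the thin hulls to all cubes of $Y_{B'}$. For each other class $\Theta'$, cover $B'$ by boundedly overlapping translates of $\ell'\Om(\Theta')$. These are new states. By \eqref{eq:avg}, their fluxes add up to
$$
\lesssim\frac{|B'|}{\ell'}\sum_{\tau\in\Theta'}a_\tau(x')=|\Om|^{1/d}|B'|^{1-1/d}\sum_{\tau\in\Theta'}a_\tau(x').
$$
By the induction hypothesis and \eqref{eq:class}, the left side of \eqref{eq:state} is
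$$
\lesssim R^{2n\eta}r^{4/d}|\Om|^{1/d}\sum_{B'}|Y_{B'}|^{1/d}|B'|^{1-1/d}V(a(x')).
$$
H\"older's inequality and \eqref{eq:flux} close the induction.

Finally, start from the state in which $\Om$ is the unit ball, $\Theta$ contains all the caps, and $\ell=CR$. Its flux is $\lesssim\|f\|_2^2$ by the trace inequality. We have $n=O(1/(u\eps))$, so $R^{2n\eta}\le r^\eps$ if $\eta$ is small enough.
\end{proof}

\section{An Exponential Sum Estimate}\label{sec-sum}

\begin{prop}\label{prop-sum}
Let $m\ge14$ and $\theta=10^{-4}$. Let $Y_1,Y_2\subset\R^m$ be $D^{1/2}$-separated sets with at most $D^{(m-1)/2}$ points each, such that $|x-y|\sim D$ for all $x\in Y_1$ and $y\in Y_2$. Then
$$
\Big|\sum_{x\in Y_1}\sum_{y\in Y_2}a_xb_ye^{i|x-y|}\Big|\lesssim D^{\frac{m-1}2-\theta}\|a\|_2\|b\|_2 .
$$
\end{prop}

The trivial bound is $D^{(m-1)/2}$. For the phase $|x'-y'|^2/(x_m-y_m)$ of the paraboloid, it is attained by lattices in two horizontal hyperplanes.

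We use a form of the double large sieve of Bombieri and Iwaniec \cite{BI}. Let $\mu,\nu$ be probability measures on a fixed ball in $\R^n$, and suppose that each gives mass $\lesssim p$ to every cube of side $1/\La$. Let $T$ be an invertible matrix with $\|T\|\lesssim\La$. If $|a|,|b|\le1$, then
\begin{equation}\label{eq:sieve}
\Big|\iint a(x)b(y)e^{ix\cdot Ty}\,d\mu(x)d\nu(y)\Big|\lesssim p\La^n|\det T|^{-1/2}.
\end{equation}
Indeed, the inner integral $G(x)$ has spectrum in $B(0,C\La)$. So $\int|G|^2d\mu\lesssim p\La^n\int|G|^2\phi$ for a suitable band-limited $\phi\ge0$. The last integral is $\lesssim(\nu\times\nu)\{|T(y-y')|\le1\}\lesssim p\La^n/|\det T|$.

\begin{proof}[Proof of Proposition \ref{prop-sum}]
Decompose $a$ and $b$ dyadically. It suffices to bound the sum by $D^{(m-1)/2-2\theta}(\#Y_1\#Y_2)^{1/2}$ when $|a|,|b|\le1$. This is trivial unless $\#Y_1,\#Y_2\ge D^{(m-1)/2-4\theta}$. In that case we show that the sum is $\lesssim D^{-2\theta}\#Y_1\#Y_2$. Set
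$$
w=D^{0.66},\qquad\La=w^2/D=D^{0.32},\qquad\eta=D^{-0.075},\qquad P=D^{0.505}.
$$

Partition $\R^m$ into cubes of side $w$. Discard from each $Y_i$ the cubes containing fewer than $\La^{m/2}/P$ of its points. This removes $\lesssim D^{m/2}/P\le D^{-0.004}\#Y_i$ points, which is acceptable. Choose $x$ uniformly from what remains of $Y_1$, and then $x'$ uniformly from the points of $Y_1$ in the same cube. Choose $y,y'\in Y_2$ independently in the same way. We apply Cauchy--Schwarz twice on each pair of cubes, and then H\"older's inequality:
$$
\big|\E\,a_xb_ye^{i|x-y|}\big|^4\le\E\,e^{i\Psi},\qquad\Psi=|x-y|-|x'-y|-|x-y'|+|x'-y'| .
$$
It is enough to prove $\E\,e^{i\Psi}\lesssim D^{-0.002}$.

Put $h=(x'-x)/w$, $k=(y'-y)/w$, $\tilde x=x/D$, $\tilde y=y/D$ and $z=\tilde x-\tilde y$. By separation, the law of $\tilde x$ gives mass $\lesssim P\La^{-m}$ to cubes of side $1/\La$. Given $x$, the law of $h$ gives mass $\lesssim Pt^{-m}$ to cubes of side $1/t$, for $1\le t\le\La^{1/2}$. So the law of $(\tilde x,h)$ gives mass $\lesssim P^2\La^{-3m/2}$ to cubes of side $1/\La$ in $\R^{2m}$. The same bounds hold for $(\tilde y,k)$.

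Let $p=(p_1,p_2,p_3,p_4)=(|z|^2/2,\ h\cdot z,\ k\cdot z,\ h\cdot k)$. By Taylor's formula,
$$
\Psi=-\La\psi(p)+O(w^3/D^2),\qquad\psi(p)=\frac{p_4}{|z|}-\frac{p_2p_3}{|z|^3},\qquad w^3/D^2=D^{-0.02}.
$$
Regard $|z|=\sqrt{2p_1}$ as a function of $p$, and write $\psi_j=\partial\psi/\partial p_j$. Then
$$
\psi_1=-\frac{p_4}{|z|^3}+\frac{3p_2p_3}{|z|^5},\qquad\psi_2=-\frac{p_3}{|z|^3},\qquad\psi_3=-\frac{p_2}{|z|^3},\qquad\psi_4=\frac1{|z|},
$$
and therefore
\begin{equation}\label{eq:det}
\psi_2\psi_3-\psi_1\psi_4=|z|^{-4}\Delta,\qquad\Delta=p_4-\frac{2p_2p_3}{|z|^2}=h\cdot\mathcal R_zk .
\end{equation}
Here $\mathcal R_z$ is the reflection in $z^\perp$.

\emph{Small $\Delta$.} Condition on $x$ and $y$. Then $h$ and $k$ are independent, and \eqref{eq:sieve} gives $|\E\,e^{it\Delta}|\lesssim P|t|^{-m/2}$ for $1\le|t|\le1/\eta$. Using a band-limited majorant of an interval, we get
$$
\mathbb P(|\Delta|\le2\eta)\lesssim\eta\int_{|t|\le1/\eta}\min\{1,P|t|^{-m/2}\}\,dt\lesssim\eta P^{2/m}\le D^{-0.002}.
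$$

\emph{Large $\Delta$.} Multiply $e^{-i\La\psi(p)}$ by a smooth cutoff that vanishes where $|\Delta|\le\eta$ and equals $1$ where $|\Delta|\ge2\eta$. Split the product smoothly over $O(\La^2)$ cubes of side $\La^{-1/2}\ll\eta$ that cover the range of $p$. The piece on the cube with center $p^0$ is $e^{-i\La\nabla\psi(p^0)\cdot p}$ times a bump function adapted to that cube. Up to a rapidly decaying error, it is a superposition, with total mass $O(1)$, of exponentials $e^{is\cdot p}$ with $|s+\La\nabla\psi(p^0)|\le\La^{0.6}$. Since $\La^{0.6}\ll\eta\La$, \eqref{eq:det} shows that $|s_2s_3-s_1s_4|\gtrsim\eta\La^2$.

Apart from terms that depend only on $(\tilde x,h)$ or only on $(\tilde y,k)$, the phase $s\cdot p$ equals
$$
-s_1\,\tilde x\cdot\tilde y+s_3\,\tilde x\cdot k-s_2\,h\cdot\tilde y+s_4\,h\cdot k .
$$
This bilinear form on $\R^{2m}$ has norm $O(\La)$ and determinant $(s_2s_3-s_1s_4)^m$. By \eqref{eq:sieve}, the total contribution of large $\Delta$ is
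\[
\lesssim\La^2\cdot P^2\La^{-3m/2}\cdot\La^{2m}(\eta\La^2)^{-m/2}=D^{1.65-0.1225m}\le D^{-0.06}.\qedhere
\]
\end{proof}

\section{Main Inductive Proposition}\label{sec-mip}

We return to the example $(F,X)$ of Section \ref{sec-eg}. A \emph{refinement} is a union of unit cubes $Y\subset X$ with $|Y|\gtrapprox|X|$. By \eqref{eq:X}, every refinement satisfies $\int_Y|F|^2\approx R^{\alpha/d}$.

\begin{prop}\label{prop-induct}
There is $\eps=\eps(d)\in(0,1/10)$ with the following property. Let $0<b\le\eps u$ and $u+b\le1/2$. If a refinement $Y$ satisfies $A(R^u;Y)\lessapprox R^b$, then some refinement $Y'\subset Y$ satisfies $A(R^{u+b};Y')\lessapprox R^b$.
\end{prop}

This implies Theorem \ref{thm-main}. Take $u$ from Proposition \ref{prop-base} and put $b=\eps u$. Finitely many applications of Proposition \ref{prop-induct} give an exponent $u'\ge1/2-b$ and a refinement $Y$ with $A(R^{u'};Y)\lessapprox R^b$. Then
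$$
R^{\alpha/d}\lessapprox\int_Y|F|^2\lesssim R\,\ka(R^{u'};Y)\lessapprox R^{1/2+2b}.
$$
This is false, because $b<1/20$ and $\alpha/d\ge14/15$. So the example does not exist.

\begin{proof}[Proof of Proposition \ref{prop-induct}]
Let $r=R^{u+b}$ and $r_0=R^u\ge r^{1-\eps}$. Summing over $r_0$-cubes gives $A(r;Y)\le r^{C\eps}$. Hence $\ka(s;Y)\le r^{C\eps}/s$ for all $s\le r$. We apply Lemma \ref{lem-rescale} to $F$ and $Y$ twice: first for any $s\le r$, using $\ka(s^2)\lesssim\ka(s)$, and then for $s=\sqrt r$. By \eqref{eq:rho}, the results are
\begin{equation}\label{eq:sparse}
|X\cap B(x,s)|\le r^{C\eps}s^{d/2}\quad(1\le s\le r),\qquad|X\cap B(x,\sqrt r)|\le r^{1/2+C\eps}.
\end{equation}

For $Y'\subset Y$, the number $A(r;Y')$ is the largest norm of $1_{Y'\cap Q}EE^*1_{Y'\cap Q}$ over $r$-cubes $Q$, and $EE^*$ is convolution with $\widehat\sigma$. Divide $Q$ into $r_0$-cubes. The pairs of equal or adjacent cubes contribute $\lesssim A(r_0;Y)\lessapprox R^b$ in total. There are at most $r^{C\eps}$ other pairs $(Q_1,Q_2)$. So it suffices to find a refinement $Y'$ such that every such pair satisfies
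\begin{equation}\label{eq:goal}
\|1_{Y'\cap Q_1}EE^*1_{Y'\cap Q_2}\|\le r^{C\eps-\sqrt\eps}.
\end{equation}
On these pairs the kernel is $O(r^{C\eps-(d-1)/2})$. If $\varrho(u+b)\ge(d/2+1)(u+b)$, then $|X\cap Q|\lessapprox r^{d/2-1}$, and \eqref{eq:goal} holds with $Y'=Y$. We may therefore assume the opposite, which gives
\begin{equation}\label{eq:Xr}
|N_r(X)|\lessapprox r^{d/2+1}R^\alpha .
\end{equation}

\subsection{Broad case}
Apply Proposition \ref{prop-broad} to the $r$-cubes meeting $X$. Enlarge each thin body of type (a) to the intersection of its slab with the unit ball. For each thin body $\Om_i$ assigned to $Q$, take a bump $m_{Q,i}$ adapted to $\Om_i$ and equal to $1$ on $2\Om_i$. Put
$$
F_Q^{br}=\prod_i(1-m_{Q,i}(D))F .
$$
Only caps in $\mathcal B(Q)$ contribute to $F_Q^{br}$. We use \eqref{eq:nbhd}, local orthogonality and the first part of Lemma \ref{lem-transport}, and then Proposition \ref{prop-broad} and \eqref{eq:Xr}:
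$$
\sum_Q\int_{Y\cap Q}|F_Q^{br}|^2\lesssim\ka(r;Y)\sum_Q|Q|\sum_{\tau\in\mathcal B(Q)}\en{F_\tau}_{B(x_Q,r)}\lessapprox r^{-\frac12+\frac5d+C\eps}R^{\alpha/d}.
$$
The exponent of $r$ is negative. So $\int_q|F-F_Q^{br}|^2\gtrsim M$ for most unit cubes $q\subset Y$.

\subsection{Narrow case}
The difference $F-F_Q^{br}$ is a sum of $O(1)$ terms, with the $r$-local multipliers $m_{Q,i}\prod_{i'<i}(1-m_{Q,i'})$. Hence there is a refinement $Y_1\subset Y$, and one such multiplier $m_Q$ for each $Q$, such that
$$
\int_q|m_Q(D)F|^2\gtrsim M\qquad(q\subset Y_1\cap Q).
$$
We may assume that the corresponding thin bodies all have the same type.

They cannot have type (b). In that case the polar body is comparable to a box of volume $\gtrsim r^2$ with sides $a_l\in[1,r]$. This box is tiled by boxes with sides $\min\{a_l,\sqrt r\}\ge\sqrt{a_l}$, which have volume $\gtrsim r$. By \eqref{eq:sparse}, $X$ has density at most $r^{-1/2+C\eps}$ in every translate of the polar body. Lemma \ref{lem-dual} then shows that $Y_1$ is not a refinement.

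So the bodies have type (a), with normals $\nu_Q$. For each $Q$, tile space by tubes of width $1$ and length $r^{1-\eps}$ parallel to $\nu_Q$, and assign the cubes of $Y_1\cap Q$ to tubes by their centers. Let $Y'$ consist of the cubes in tubes that receive at least $r^{1-2\eps}$ cubes. Lemma \ref{lem-dual}, with $\lambda=r^{-\eps}$, gives $|Y_1\setminus Y'|\le r^{-\eps/2}|X|$. Thus $Y'$ is a refinement. We now verify \eqref{eq:goal} for it.

Fix $Q$, put $m=d-1$, and use coordinates $(z,t)\in\R^m\times\R$ in which $\nu_Q$ is the $t$-axis. Let $Z\subset\R^m$ be the union of the unit cubes that meet the projection of $Y'\cap Q$. Above a bounded neighborhood of each of these cubes there are at least $r^{1-2\eps}$ cubes of $X\cap Q$. The part of $Q$ above a ball of radius $s$ is covered by $O(r/s)$ balls of radius $s$. So \eqref{eq:sparse} gives
\begin{equation}\label{eq:Z}
|Z\cap B(z,s)|\le r^{C\eps}s^{\frac{m-1}2}\quad(s\ge1),\qquad|Z\cap B(z,\sqrt r)|\le r^{C\eps}.
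\end{equation}

Take a Whitney decomposition of $\R^m\times\R^m$ into products $I\times I'$. Either $I,I'$ are equal or adjacent $\sqrt r$-cubes, or they are $s$-cubes at distance $\sim s$, where $\sqrt r\le s\lesssim r$. Each cube occurs in $O(1)$ products. Up to a factor $\log r$, it is therefore enough to treat one product.

For a product of the first kind, the relevant parts of $Y'\cap Q$ have measure at most $r^{1+C\eps}$. The pointwise bound on the kernel then gives \eqref{eq:goal}.

For a product of the second kind, enlarge the two sets to $(Z\cap I)\times\R$ and $(Z\cap I')\times\R$. Let $\sigma'$ be the surface measure on $S^{m-1}$. In the coordinates $\xi=(\beta\omega,\zeta)$, with $\beta=\sqrt{1-\zeta^2}$, we have $d\sigma=\beta^{m-2}d\sigma'(\omega)\,d\zeta$. By Plancherel's theorem in $t$, it suffices to bound the kernels
$$
\beta^{m-2}\,\widehat{\sigma'}(\beta(z-z')),\qquad0<\beta\le1,
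$$
as operators from $L^2(Z\cap I')$ to $L^2(Z\cap I)$. By \eqref{eq:Z} and the decay of $\widehat{\sigma'}$, the norm is at most $r^{C\eps}\beta^{(m-3)/2}$. This is enough if $\beta\le r^{-\sqrt\eps}$.

Otherwise put $D=\beta s\ge r^{1/3}$, and recall that
$$
\widehat{\sigma'}(z)=\sum_\pm c_\pm|z|^{-\frac{m-1}2}e^{\pm i|z|}+O(|z|^{-\frac{m+1}2}).
$$
The error term contributes at most $r^{C\eps}/D$. In the main terms, a Fourier expansion on $I\times I'$ replaces the smooth amplitude by the constant $D^{-(m-1)/2}$.

By \eqref{eq:Z}, we can divide the unit cubes of $Z\cap I$, and likewise those of $Z\cap I'$, into $r^{C\sqrt\eps}$ families with two properties. The cubes in a family are $\beta^{-1}D^{1/2}$-separated, and each family has at most $D^{(m-1)/2}$ members. Fix two families, and fix the positions of $z$ and $z'$ relative to their unit cubes. After dilation by $\beta$, Proposition \ref{prop-sum} applies. Integrating over the positions and summing over the families, we bound the norm by
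$$
r^{C\sqrt\eps}D^{-\theta}\le r^{C\sqrt\eps-\theta/3}.
$$
This is at most $r^{-\sqrt\eps}$ when $\eps=\eps(d)$ is small enough, which proves \eqref{eq:goal}.
\end{proof}

\end{document}
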